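\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\de}{\partial}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Null}{\mathrm{Null}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\tr}[2]{\mathrm{tr}_{#1}{#2}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Singular loci at infinite time]{Singular loci of the K\"ahler-Ricci flow at infinite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a compact K\"ahler manifold with semiample canonical bundle, the points where the curvature of the normalized K\"ahler-Ricci flow blows up at infinite time form an analytic subvariety, and we determine this subvariety. This is the infinite time counterpart of a theorem of Collins-Tosatti. It completes, in all dimensions, the classification of singularity types begun by Tosatti-Zhang. We prove the same result for collapsing Ricci-flat K\"ahler metrics on fibered Calabi-Yau manifolds.
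\end{abstract}

\maketitle

\section{Introduction}

This paper is about the location of the singularities of the K\"ahler-Ricci flow. Let $(X,\omega_0)$ be a compact connected K\"ahler manifold of dimension $n$. Feldman-Ilmanen-Knopf \cite{FIK} and Campana asked whether the flow starting at $\omega_0$ becomes singular exactly along an analytic subvariety. When the maximal existence time is finite, Collins-Tosatti \cite{CT} showed that it does, and that the subvariety is the null locus of the limiting class. Our aim is to settle the other case, in which the flow is immortal.

This case occurs exactly when $K_X$ is nef \cite{TiZ}, and one then studies the normalized flow
\begin{equation}\label{krf}
\frac{\de}{\de t}\omega=-\Ric(\omega)-\omega,\qquad \omega(0)=\omega_0 .
\end{equation}
Its \emph{singular locus} $\Sigma$ is the set of points of $X$ which have no neighborhood on which $|\Rm(\omega(t))|_{\omega(t)}$ is bounded independently of $t$. In Hamilton's terminology, the flow is of type III if $\Sigma$ is empty, and of type IIb otherwise. From the definition one only sees that $\Sigma$ is closed.

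\begin{que}
Is $\Sigma$ an analytic subvariety of $X$, and if so, which one?
\end{que}

The null locus cannot be the answer, since it is all of $X$ whenever $K_X$ is not big. As is usual in this subject, we assume that $K_X$ is semiample. Let $f:X\to Y\subset\mathbb{P}^N$ be the map onto the canonical model. The variety $Y$ is normal and the fibers $X_y=f^{-1}(y)$ are connected. Write $\kappa=\dim Y$ and $m=n-\kappa$. The smooth fibers are Calabi-Yau $m$-folds, and we call them \emph{flat} if they are finite \'etale quotients of complex tori (this includes the case $m=0$). The sheaf $\F=\ker df\subset T_X$ is a singular foliation of rank $m$, and we let $\Sing(\F)$ be the analytic set where it is not a subbundle. Define
\begin{equation}\label{Z}
Z=f(\Sing(\F))\cup\{y\in Y\ |\ \dim X_y>m\},
\end{equation}
which is a proper analytic subvariety of $Y$. The main result is:

\begin{thm}\label{main}
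Let $X$ be a compact K\"ahler manifold with $K_X$ semiample, and let $\omega(t)$ be any solution of \eqref{krf}. Then $\Sigma$ is an analytic subvariety of $X$. More precisely,
\[
\Sigma=\begin{cases} f^{-1}(Z)&\text{if the smooth fibers of $f$ are flat,}\\ X&\text{otherwise.}\end{cases}
\]
On every open set $U$ which meets $\Sigma$ we have $\sup_U|\Rm(\omega(t))|_{\omega(t)}\to\infty$ as $t\to\infty$, while on $X\backslash\Sigma$ the forms $\omega(t)$ converge in $C^\infty_{\rm loc}$.
\end{thm}

In particular $\Sigma$ is a union of whole fibers, and it does not depend on $\omega_0$. The theorem contains a rigidity statement: a curvature bound near a single point, along a single sequence of times, forces a neighborhood of the entire fiber through that point to be an \'etale quotient of a smooth family of tori.

If $\kappa=n$, then $\Sigma$ is the exceptional locus of $f$, which is $\Null(K_X)$. If $X$ is a minimal properly elliptic surface, then $\Sigma$ is the union of the singular fibers which are not multiples of smooth curves. So $\Sigma$ neither contains nor is contained in the critical locus of $f$ in general: it includes the smooth points of a nodal fiber, and it misses a smooth multiple fiber.

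The abundance conjecture predicts that a nef canonical bundle is always semiample. This is known when $n\leq 3$ \cite{CHP, DO}, and a numerical form of it has been announced in all dimensions \cite{OAI}; we make no use of the announcement. Combining Theorem \ref{main} with \cite{CT} gives:

\begin{cor}\label{all}
Let $X$ be a compact K\"ahler manifold for which the abundance conjecture holds, for instance one of dimension at most $3$. Then the singularities of every K\"ahler-Ricci flow on $X$, at finite or at infinite time, form along an analytic subvariety.
\end{cor}

The closest earlier work is that of Tosatti-Zhang \cite{TZ}, who studied when $\Sigma$ is empty. They decided this for $\kappa=0$, for $\kappa=n$ and for surfaces. For $0<\kappa<n$ they showed that the flow is of type IIb if the smooth fibers are not flat, or if a singular fiber has a uniruled component. They also bounded the curvature near flat smooth fibers, following \cite{GTZ, FZ1, HT}. This left open the general case of flat smooth fibers in the presence of singular ones. Y. Zhang \cite{ZY} later proved that the singularity type does not depend on $\omega_0$, and Fong-Zhang \cite{FZ2} proved the same for the set of fibers near which the curvature is unbounded. Theorem \ref{main} identifies these fibers, and so finishes the classification:

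\begin{cor}\label{type}
If $K_X$ is semiample, the K\"ahler-Ricci flow on $X$ is of type III if and only if the smooth fibers of $f$ are flat, $f$ is equidimensional, and $\ker df$ is a subbundle of $T_X$.
\end{cor}

The method also applies to degenerations of Ricci-flat metrics. Let $X$ be a compact K\"ahler manifold with $c_1(X)=0$ in $H^2(X,\mathbb{R})$, and let $f:X\to Y\subset\mathbb{P}^N$ be a surjective holomorphic map with connected fibers onto a normal variety. Let $\chi$ be the pullback of a K\"ahler form on $\mathbb{P}^N$.

\begin{thm}\label{cy}
The conclusions of Theorem \ref{main} hold for the Ricci-flat K\"ahler metrics $\omega(t)$ in the classes $[\chi]+e^{-t}[\omega_0]$, as $t\to\infty$.
\end{thm}

The difficulty in both theorems is that the metrics near a singular fiber are understood only in special cases, where they can be constructed by gluing as in \cite{GW}. We do not attempt to describe them. Instead, from a curvature bound near one point of $X_y$ we build a smooth family of tori $\A$ and a meromorphic map $\Phi:\A\dashrightarrow X$. If $\Phi$ had a point of indeterminacy, the currents $e^t\Phi^*\omega(t)$ would all have the same positive Lelong number there. We rule this out with a Liouville argument for their rescaled limit (Theorem \ref{extend}). For the curvature bound away from $\Sigma$ we use the stretching of the fibers introduced by Gross-Tosatti-Zhang \cite{GTZ}, together with Savin's small perturbation theorem, which was applied to collapsing Calabi-Yau metrics by Li \cite{Li}. Two things are not achieved here: we do not remove the semiampleness hypothesis, and we obtain no rate for the blowup at a given point of $\Sigma$.

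Section \ref{sectprel} collects the known estimates, deduces the corollaries, and proves the curvature bound outside $f^{-1}(Z)$. The blowup statement is proved in Section \ref{sectproof}, and Section \ref{sectcy} deals with Theorem \ref{cy}.

\section{Preliminaries}\label{sectprel}

In this section and the next $K_X$ is semiample, and $f$ is given by $|\ell K_X|$. Let $Y^\circ$ be the Zariski open set of smooth points of $Y$ over which $f$ is a submersion, and let $X^\circ=f^{-1}(Y^\circ)$. By smooth fibers we mean those over $Y^\circ$. They are all diffeomorphic, and a compact K\"ahler manifold diffeomorphic to a torus is a complex torus \cite{Cat}. So if one of them is flat, they all are.

Set $\chi=\frac1\ell f^*\omega_{FS}$ and $\hat\omega_t=(1-e^{-t})\chi+e^{-t}\omega_0$, and fix a volume form $\Omega$ with $\ddb\log\Omega=\chi$. Then $\omega(t)=\hat\omega_t+\ddb\vp(t)$, where
\begin{equation}\label{ma}
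\omega(t)^n=e^{-mt}e^{\vp+\dot\vp}\,\Omega,\qquad \vp(0)=0 .
\end{equation}
We write $\beta$ for the Euclidean form of any coordinate chart. The letters $c,C$ denote positive constants independent of $t$.

We use the following known results.

\begin{thm}\label{known}
In this setting:
\begin{enumerate}
\item[(i)] The functions $\vp$, $\dot\vp$ and the scalar curvature $R$ are uniformly bounded on $X\times[0,\infty)$.
\item[(ii)] $\vp(t)$ converges in $L^1$ to a bounded $\chi$-PSH function $\vp_\infty$. On $X^\circ$, the current $\omega_\infty=\chi+\ddb\vp_\infty$ is the pullback of a K\"ahler metric on $Y^\circ$, and $\omega(t)\to\omega_\infty$ locally uniformly.
\item[(iii)] For $y\in Y^\circ$, the metrics $e^t\omega(t)|_{X_y}$ converge smoothly to the Ricci-flat metric $\omega_y$ in $[\omega_0|_{X_y}]$. At points of $X_y$ we have
\begin{equation}\label{limit}
\binom{n}{\kappa}\omega_\infty^\kappa\wedge\omega_y^m=e^{\vp_\infty}\Omega .
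\end{equation}
\item[(iv)] If $w$ is a bounded $\hat\omega_t$-PSH function with $\sup_X w=0$ and $(\hat\omega_t+\ddb w)^n=e^{-mt}F\Omega$, then $|w|\leq C$, where $C$ depends on $F$ only through a bound for $\|F\|_{L^2}$.
\end{enumerate}
\end{thm}

Part (i) is from \cite{ST3}, parts (ii) and (iii) are from \cite{ST2, TWY, TZ}, and part (iv) is from \cite{EGZ, DPa}. For $\kappa=0$ see \cite{Ca}, and for $\kappa=n$ see \cite{TiZ, ZZ}. Since $\chi$ vanishes on the fibers of $f$, which are compact and connected, $\vp_\infty$ is constant on each of them.

We will need uniform convergence across singular fibers. It follows from a standard stability argument.

\begin{lem}\label{unif}
If $\vp_\infty$ is continuous on an open set $V\subset X$, then $\vp(t)\to\vp_\infty$ and $\dot\vp(t)\to0$ locally uniformly on $V$.
\end{lem}

\begin{proof}
Hartogs' lemma gives $\vp\leq\vp_\infty+o(1)$ on compact subsets of $V$. For the lower bound, fix $0<\delta<1$ and $L>1$. The function $v=(1-e^{-t})\vp_\infty$ is $\hat\omega_t$-PSH, and the set $E=\{\vp<v-\delta\}$ has $\int_E\Omega\leq L^{-2}$ for large $t$. Solve
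\[
(\hat\omega_t+\ddb w)^n=a_te^{-mt}(1+L\mathbf{1}_E)\Omega,\qquad \sup_Xw=0 .
\]
The normalizing constant satisfies $c\leq a_t\leq C$, and $|w|\leq C$ by Theorem \ref{known} (iv), with constants independent of $\delta$ and $L$. So $v'=(1-\delta)v+\delta w$ satisfies $|v'-v|\leq C_0\delta$, and the set $E'=\{\vp<v'-(C_0+1)\delta\}$ is contained in $E$. The comparison principle and \eqref{ma} give
\[
c\,\delta^nL\int_{E'}\Omega\leq e^{mt}\int_{E'}(\hat\omega_t+\ddb v')^n\leq e^{mt}\int_{E'}\omega(t)^n\leq C\int_{E'}\Omega .
\]
If $L$ is large in terms of $\delta$, then $E'$ has measure zero. Hence $\vp\geq v-(2C_0+1)\delta$ almost everywhere, and so everywhere, for large $t$. This proves the first claim. The second follows from it, because $\ddot\vp=-\dot\vp-R-\kappa$ is bounded.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{all} and \ref{type}]
If $K_X$ is not nef, the maximal existence time is finite and \cite{CT} applies. If it is nef, then it is semiample by abundance and Theorem \ref{main} applies. This gives Corollary \ref{all}. Corollary \ref{type} is the case $\Sigma=\emptyset$ of Theorem \ref{main}.
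\end{proof}

Next we describe $f$ near a fiber over $Y\backslash Z$.

\begin{lem}\label{model}
Suppose that the smooth fibers are flat, and let $y\notin Z$. Then there are a ball $D\subset\C^\kappa$, a proper holomorphic submersion $\pi:\A\to D$ whose fibers are complex tori, a finite \'etale covering $\Phi$ from $\A$ to a neighborhood of $X_y$, and a finite map $g$ from $D$ onto a neighborhood of $y$, such that $f\circ\Phi=g\circ\pi$ and
\begin{equation}\label{schwarz}
\Phi^*\omega(t)\geq c\,\pi^*\beta\quad\text{for all }t\geq 0.
\end{equation}
\end{lem}

\begin{proof}
We may assume $\kappa>0$. Near $X_y$ the sheaf $\F$ is a regular foliation. In a foliation chart $f$ factors through a map $g:(D,0)\to(Y,y)$ defined on a transversal, and $g$ is finite because $\dim X_y=m$. So the reduced fiber $X_y$ is a compact leaf. Its holonomy group $\Gamma$ preserves $g$, and is therefore finite. By Reeb stability, a saturated neighborhood of $X_y$ has an \'etale $\Gamma$-cover $N$ on which the leaves are the fibers of a proper holomorphic submersion $N\to D$. Since the fibers of $f$ are connected and $Y$ is normal, $g$ identifies $D/\Gamma$ with a neighborhood of $y$. It is unramified over $Y^\circ$. The fibers of $N\to D$ are diffeomorphic to flat manifolds, so a further finite \'etale cover $\A\to N$ is a family of tori.

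To prove \eqref{schwarz} we first make $g$ global. By the comparison theorem \cite[Exp. XVI, Th\'eor\`eme 4.1]{SGA}, applied to $R^1j_*\Gamma$ for the inclusion $j:Y^\circ\to Y$, the $\Gamma$-covering defined by $g$ over $Y^\circ$ comes from an \'etale neighborhood of $y$. Normalizing $Y$ in the function field of this algebraic covering, we get a normal projective variety $Y'$, finite over $Y$, and a point $y'$ such that $(Y',y')\cong(D,0)$ over $Y$. Let $X'$ be the normalization of the main component of $X\times_YY'$. Over $D$ it coincides with $N$, so the finite map $X'\to X$ is a local biholomorphism near the fiber over $y'$. We pull everything back to $X'$ without changing notation.

Embed $Y'$ by a power of the pullback of $\mathcal{O}_Y(1)$, and let $\omega'$ be the resulting Fubini-Study form. Then $\omega'=q\chi+\ddb\theta$ for some $q>0$ and a bounded smooth function $\theta$. Since $\hat\omega_t\geq c\chi$, there is $c_0>0$ with $\hat\omega_t+c_0\ddb\theta\geq c_0\omega'$. Choose $\sigma\in H^0(Y',\mathcal{O}(r))$ with $\sigma(y')\neq0$, such that $X'\to X$ is a local biholomorphism on $\{\sigma\neq0\}$. On this set $\omega(t)$ solves \eqref{krf}. With $u=\tr{\omega}{\omega'}$, the parabolic Schwarz lemma \cite{ST1} and Theorem \ref{known} (i) give, wherever $u>0$,
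\begin{gather*}
(\de_t-\Delta)\log u\leq Cu+1,\qquad (\de_t-\Delta)\log|\sigma|^2=ru,\\
(\de_t-\Delta)(\vp-c_0\theta)\geq c_0u-C .
\end{gather*}
Some power $\sigma^b$ annihilates the coherent sheaf $\Omega^1_{X'/X}$, so $|\sigma|^{2b}u$ is bounded on each finite time interval. Hence
\[
Q=\log(|\sigma|^{2b+2}u)-A(\vp-c_0\theta)
\]
tends to $-\infty$ along $\{\sigma=0\}$. For $A$ large we have $(\de_t-\Delta)Q\leq C-u$, and the maximum principle gives $Q\leq C$. Near $y'$ the section $\sigma$ does not vanish and $\omega'$ is a K\"ahler form on $D$. So \eqref{schwarz} holds after shrinking $D$.
\end{proof}

We can now prove one half of Theorem \ref{main}.

\begin{thm}\label{easy}
If the smooth fibers are flat, then $\Sigma\subset f^{-1}(Z)$, and $\omega(t)\to\omega_\infty$ in $C^\infty_{\rm loc}(X\backslash f^{-1}(Z))$.
\end{thm}

\begin{proof}
Let $y\notin Z$. We work on the family $\A$ of Lemma \ref{model}, shrinking $D$ when needed, and write $\chi=\ddb\rho$ with $\rho$ smooth on $D$.

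The function $\rho+\vp_\infty$ is bounded and plurisubharmonic on $D$. On $g^{-1}(Y^\circ)$ its complex Hessian is at least $c\beta$ by \eqref{schwarz}. Integrating \eqref{limit} over the fibers of $\pi$ shows that the determinant of this Hessian is $e^{\vp_\infty}$ times a smooth positive function on $D$. So the Hessian is also bounded above there. Being bounded, $\rho+\vp_\infty$ puts no mass on analytic subsets, and it follows that it has bounded Laplacian and solves the same equation on all of $D$. By \cite{W1} and the Schauder estimates, $\rho+\vp_\infty$ is smooth and strictly plurisubharmonic on $D$. In particular, by Lemma \ref{unif}, $\vp(t)\to\vp_\infty$ uniformly near $X_y$.

By \cite{GTZ, HT}, the universal cover of $\A$ can be identified with $D\times\C^m$, with coordinates $(z,\zeta)$ and deck transformations acting by translation in $\zeta$, in such a way that $\omega_0=\ddb(\eta+\xi)$. Here $\xi$ is a smooth function on $\A$, and $\eta$ is smooth, plurisubharmonic, strictly so in $\zeta$, and satisfies $\eta(z,\lambda\zeta)=\lambda^2\eta(z,\zeta)$ for $\lambda>0$. The function $\log(\Omega/\beta^n)$ is periodic and pluriharmonic in $\zeta$, so $\Omega=G(z)\beta^n$. For $\tau\geq1$, $|\zeta|\leq1$, $-1\leq s\leq0$ and $t=\tau+s$, set
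\[
u_\tau(z,\zeta,s)=\bigl((1-e^{-t})\rho+e^{-t}(\eta+\xi)+\vp(t)\bigr)(z,e^{\tau/2}\zeta).
\]
Then $\ddb u_\tau$ is a pullback of $\omega(t)$, and \eqref{ma} becomes
\begin{equation}\label{stretched}
\de_su_\tau=\log\frac{(\ddb u_\tau)^n}{\beta^n}-u_\tau+ms+\rho-\log G .
\end{equation}
This equation does not depend on $\tau$. Its logarithmic term is uniformly bounded by Theorem \ref{known} (i). We may therefore truncate that term below by a large negative constant, and assign it the same constant when the complex Hessian is not positive. This makes \eqref{stretched} a degenerate parabolic equation defined for all Hessians.

As $\tau\to\infty$, $u_\tau$ converges uniformly to $u_\infty=\rho+\vp_\infty+e^{-s}\eta$. This function is smooth and strictly plurisubharmonic, and it solves \eqref{stretched} because uniform limits of viscosity solutions are solutions. We apply the parabolic version \cite{W2} of Savin's theorem \cite{Sa}: if a degenerate parabolic equation is smooth and uniformly parabolic near the jets of a smooth solution, then any solution which is sufficiently close to it in $C^0$ is close to it in $C^{2,\alpha}$ on a smaller cylinder. With the Schauder estimates, this gives $u_\tau(\cdot,0)\to u_\infty(\cdot,0)$ smoothly near $(z,\zeta)=(0,0)$.

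For large $\tau$ this neighborhood, once stretched, covers a fixed neighborhood of $X_y$, so the curvature of $\omega(\tau)$ is bounded there. Finally, $\omega(\tau)$ is the pullback of $\ddb u_\tau(\cdot,0)$ by $(z,\zeta)\mapsto(z,e^{-\tau/2}\zeta)$, and $\eta(z,0)=0$. So $\omega(\tau)$ converges smoothly to $\omega_\infty$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sectproof}

Throughout this section we are given a nonempty open set $U\subset X$ and times $t_j\to\infty$ such that the metrics $\omega_j=\omega(t_j)$ satisfy
\begin{equation}\label{bound}
\sup_U|\Rm(\omega_j)|_{\omega_j}\leq C .
\end{equation}
We must show that the smooth fibers are flat and that $f(U)\cap Z=\emptyset$. We first use \eqref{bound} to see that $f$ and $\omega_j$ look like products near one point of a given fiber. This controls the lattices of the nearby smooth fibers, which then fit into a family of tori. The last step compares that family with $X$ along the rest of the fiber, where we have no curvature bound. We pass to subsequences freely.

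\begin{lem}\label{flat}
The smooth fibers of $f$ are flat.
\end{lem}

\begin{proof}
Let $X_y$ be a smooth fiber which meets $U$. Bisectional curvature decreases in complex submanifolds, so that of $e^{t_j}\omega_j|_{X_y}$ is at most $Ce^{-t_j}$ on $U\cap X_y$. By Theorem \ref{known} (iii), the Ricci-flat metric $\omega_y$ has nonpositive, hence zero, bisectional curvature there. Since $\omega_y$ is real analytic, it is flat, and Bieberbach's theorem applies.
\end{proof}

From now on fix $y\in f(U)$.

\begin{lem}\label{local}
There is a chart $D\times P\subset U$ centered at a point of $X_y$, where $D\subset\C^\kappa$ and $P\subset\C^m$ are balls with coordinates $z$ and $w$, with the following properties.
\begin{enumerate}
\item[(i)] $f(z,w)=g(z)$, where $g:D\to Y$ is open and $g^{-1}(y)=\{0\}$.
\item[(ii)] $\vp+\dot\vp\to\vp_\infty$ uniformly on a neighborhood of $X_y$, and $\vp_\infty$ is continuous there.
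\item[(iii)] The matrices $H_j$ of $\omega_j$ in the frames $(\de/\de z,\,e^{t_j/2}\de/\de w)$ converge in $C^1(\overline{D\times P})$ to a positive definite matrix $H$. Over $D^\circ=g^{-1}(Y^\circ)$ this matrix is block diagonal, with blocks $\omega_\infty$ and $\omega_{g(z)}$.
\item[(iv)] The second block $h(z)$ of $H(z,0)$ satisfies $\ddb\log\det h\leq C\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a point $x\in U$ at which the reduced fiber $X_y$ is smooth, and a coordinate ball $B(x,2r_0)\Subset U$ in which $X_y$ is a linear subspace, of dimension $d\geq m$.

\emph{Step 1: $\omega_j\leq C\beta$ near $x$.} This is the usual $\ve$-regularity argument. By \eqref{bound} and the Chern-Lu inequality, $e_j=\tr{\beta}{\omega_j}$ satisfies $\Delta_\beta e_j\geq-Ce_j^2$. The forms $\omega_j$ have uniformly bounded local potentials, so the Lelong-Jensen formula gives
\begin{equation}\label{lelong}
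r^{2-2n}\int_{B(a,r)}e_j\,\beta^n\leq\frac{C}{\log(r_0/r)},\qquad a\in B(x,r_0),\quad r<r_0 .
\end{equation}
Let $a$ maximize $(r_0-|a-x|)^2e_j(a)$ on $B(x,r_0)$. If the maximum exceeds $4$, then $e_j\leq4e_j(a)$ on the ball of radius $e_j(a)^{-1/2}$ about $a$. Take $r=\delta e_j(a)^{-1/2}$, with $\delta$ a small uniform constant. The mean value inequality shows that the average of $e_j$ on $B(a,r)$ is at least $e_j(a)/2$. The left side of \eqref{lelong} is then at least $c\delta^2$, so $r\geq c$ and $e_j(a)\leq C$. In either case $e_j\leq C$ on $B(x,r_0/2)$.

Together with \eqref{bound}, this shows that the Hermitian bundles $(T_X,\omega_j)$ have curvature bounded with respect to the fixed metric $\beta$ near $x$. In particular, every nonzero local holomorphic section $s$ of $T_X$, $T_X^*$ or their exterior powers satisfies
\begin{equation}\label{qpsh}
\ddb\log|s|_{\omega_j}^2\geq-C\beta .
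\end{equation}
So $|s|^2_{\omega_j}$ satisfies a uniform mean value inequality on every affine subspace.

\emph{Step 2: the foliation is regular at $x$.} We have $\omega_j^n\geq ce^{-mt_j}\beta^n$ by \eqref{ma}. If $d>0$, let $W$ be the component of $X_y$ through $x$. Then $\int_W\omega_j\wedge\omega_0^{d-1}=e^{-t_j}\int_W\omega_0^d$, and the mean value inequality on $W$ gives $\omega_j\leq Ce^{-t_j}\beta$ on $T_xW$. Thus, for any $d$, at least $d$ eigenvalues of $\omega_j(x)$ are at most $Ce^{-t_j}$, and all of them are at most $C$. Comparing with the determinant, we find that $d=m$ and that the other $\kappa$ eigenvalues are at least $c$.

The bundles $T_X$ and $T_X^*$ become Nakano positive near $x$ after twisting by a fixed weight. By the Ohsawa-Takegoshi theorem and \eqref{qpsh}, an $\omega_j$-orthonormal basis of $T_xX$ and its dual basis extend to holomorphic vector fields $s_{j,k}$ and $1$-forms $a_j^k$ with uniformly bounded $\omega_j$-norms on a fixed ball. The holomorphic matrix $(a_j^k(s_{j,l}))$ is uniformly bounded and equals the identity at $x$, so it is close to the identity on a smaller fixed ball. There we get
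\[
C^{-1}\omega_j\leq\sum_k ia_j^k\wedge\overline{a_j^k}\leq C\omega_j .
\]
By Step 1 we may assume that $a_j^k$ converges to a holomorphic form $a^k$. On $X^\circ$ the common kernel of the $a^k$ is $\ker\omega_\infty=\F$, so these forms have rank at most $\kappa$ everywhere. At $x$ they have rank at least $\kappa$. Hence their common kernel is a subbundle near $x$. It equals $\F$, since both sheaves are saturated.

Take a foliation chart $D\times P$ at $x$. Then $f=g(z)$, and since $d=m$ we can shrink $D$ so that $g$ has finite fibers and $g^{-1}(y)=\{0\}$. As $Y$ is normal, $g$ is open, which proves (i). By Step 1 the function $\vp_\infty$ has bounded Laplacian on $D\times P$, so it is continuous there. It is constant on the fibers of $f$ and $g$ is open, so it is continuous on $f^{-1}(g(D))$. Now (ii) follows from Lemma \ref{unif}.

\emph{Step 3: convergence of $H_j$.} For $z\in D^\circ$, the integral of $\omega_j\wedge\omega_0^{m-1}$ over $X_{g(z)}$ is a fixed multiple of $e^{-t_j}$. The mean value inequality on $\{z\}\times P$ gives $|\de/\de w_k|^2_{\omega_j}\leq Ce^{-t_j}$, after shrinking $P$, and by continuity this holds for all $z\in D$. So $H_j\leq C$. Also $\det H_j\geq c$ by \eqref{ma}, and therefore $H_j\geq c$.

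Since the curvature of $(T_X,\omega_j)$ is bounded with respect to $\beta$, on a small fixed ball there is a unitary gauge in which the connection form $A_j$ is bounded in $W^{1,p}$, for a fixed $p>2n$ \cite{Uh}. In this gauge the members of our holomorphic frame are bounded solutions of $\overline\de s=-A_j^{0,1}s$, so they are locally bounded in $W^{2,p}$. After shrinking the chart, a subsequence of $H_j$ converges in $C^1$.

Over $D^\circ$ the diagonal blocks of the limit $H$ are $\omega_\infty$ and $\omega_{g(z)}$, by Theorem \ref{known}. By \eqref{ma}, \eqref{limit} and (ii), $\det H$ is the product of their determinants. This is the equality case of Fischer's inequality, so the off-diagonal blocks vanish, and (iii) is proved.

Finally, $\ddb\log\det H_j=-\Ric(\omega_j)\leq C\beta$. Applying \eqref{qpsh} to $\de/\de z_1\wedge\dots\wedge\de/\de z_\kappa$ gives $\ddb\log\det H_j'\geq-C\beta$ for the first block $H_j'$. Subtracting and passing to the limit proves (iv).
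\end{proof}

If $m=0$, Lemma \ref{local} (i) shows that the connected fiber $X_y$ is a point, so $y\notin Z$. If $\kappa=0$, then $Z$ is empty. We therefore assume $0<\kappa<n$ from now on.

\begin{lem}\label{tori}
There are a holomorphic family of tori $\pi:\A=(D\times\C^m)/\Lambda\to D$ and a meromorphic map $\Phi:\A\dashrightarrow X$ with $f\circ\Phi=g\circ\pi$, such that:
\begin{enumerate}
\item[(i)] Over $D^\circ$ the map $\Phi$ is a local biholomorphism, and it pulls $\omega_{g(z)}$ back to the constant metric $h(z)$ on $\A_z$.
\item[(ii)] For some $\ve>0$, on $D\times\{|\zeta|<\ve\}$ we have $\Phi(z,\zeta)=(z,\Psi(z,\zeta))\in D\times P$ with $\Psi$ holomorphic.
\item[(iii)] $\Phi^*\Omega=G(z)\beta^n$, where $G$ is continuous and positive on $D$.
\end{enumerate}
\end{lem}

\begin{proof}
For $z\in D^\circ$, identify the tangent space of $X_{g(z)}$ at $(z,0)$ with $\C^m$ by means of the frame $\de/\de w$. Let $\Phi(z,\cdot):\C^m\to X_{g(z)}$ be the exponential map of the flat metric $\omega_{g(z)}$. It is the universal covering, and we let $\Lambda_z$ be the lattice of translations in its deck group. Locally over $D^\circ$ the family of fibers is finitely covered by a family of tori with a section, and $\Phi$ is induced by the relative exponential map of that family. So $\Phi$ is a local biholomorphism, and the $\Lambda_z$ form a local system of holomorphic sections of $D^\circ\times\C^m$. We have to extend it over $D$.

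The $h(z)$-covolume of $\Lambda_z$ is constant. A nonzero element of $\Lambda_z$ gives a noncontractible loop at $(z,0)$, which must leave the ball $\{z\}\times P$. By Lemma \ref{local} (iii),
\begin{equation}\label{short}
|\lambda|\geq c\qquad\text{for all }z\in D^\circ,\ \lambda\in\Lambda_z\backslash\{0\}.
\end{equation}

Next we bound the derivative of a local section $\lambda$ of $\Lambda$. The class $[\omega_0]$ defines a locally constant symplectic form on $\Lambda\otimes\mathbb{R}$. Choose a local symplectic basis, and use its first half as a holomorphic frame of $\C^m$. The period matrix is then $(I,M)$, with $M$ holomorphic and symmetric and $B=\mathrm{Im}\,M>0$. In this frame $h$ is a constant multiple of $B^{-1}$, and $\lambda=a+Mb$ with $a,b\in\mathbb{R}^m$ constant. If $\nabla$ is the Chern connection of $h$ and $v$ is a $(1,0)$ vector, then
\[
\nabla_v\lambda=\tfrac{i}{2}(\de_vM)B^{-1}\overline\lambda,\qquad
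\de_v\de_{\overline v}\log\det h=\tfrac14\,\mathrm{tr}\bigl(B^{-1}(\de_vM)B^{-1}\overline{\de_vM}\bigr).
\]
Hence $|\nabla_v\lambda|_h^2\leq(\de_v\de_{\overline v}\log\det h)|\lambda|_h^2$, an inequality which does not depend on the frame. By Lemma \ref{local} (iii) and (iv), in the original frame we get
\begin{equation}\label{lip}
|d\lambda|\leq C|\lambda|\qquad\text{on }D^\circ .
\end{equation}

So $\lambda$ stays bounded when continued along paths of bounded length. Continuing it further around a small enough circle linking $D\backslash D^\circ$ changes it by less than $c$, and hence not at all, by \eqref{short}. Loops of this kind generate $\pi_1(D^\circ)$, so $\Lambda$ has a global basis over $D^\circ$. Any two points of $D^\circ$ are joined in $D^\circ$ by a path of uniformly bounded length. So by \eqref{lip} the basis is bounded, and it extends holomorphically to $D$. Its covolume is bounded below, so it spans a lattice at every point of $D$. This defines $\A$, and (i) holds.

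For $|\zeta|<\ve$ with $\ve$ small, the point $\Phi(z,\zeta)$ lies in $\{z\}\times\frac12P$, again by Lemma \ref{local} (iii). Riemann's extension theorem then gives (ii). Thus $\Phi$ is holomorphic outside the analytic set $\pi^{-1}(D\backslash D^\circ)$, and also on an open set which meets each irreducible component of that set. By Siu's theorem \cite{Siu}, such a map into a compact K\"ahler manifold extends meromorphically to all of $\A$.

Over $D^\circ$ the function $\log(\Phi^*\Omega/\beta^n)$ is periodic and pluriharmonic in $\zeta$, so it depends only on $z$. At $\zeta=0$ the differential of $\Phi$ is the identity. So $G(z)$ is the density of $\Omega$ at $(z,0)$, which proves (iii).
\end{proof}

It remains to remove the indeterminacy of $\Phi$.

\begin{thm}\label{extend}
The map $\Phi$ is holomorphic in a neighborhood of the central fiber $\A_0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
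Assume Theorem \ref{extend}. By Lemma \ref{tori} (iii), $\Phi$ is a local biholomorphism near $\A_0$. Since $f\circ\Phi=g\circ\pi$ and $g^{-1}(y)=\{0\}$, the compact set $\Phi(\A_0)$ is open in $X_y$, and so it equals $X_y$. Thus $\dim X_y=m$, and near each point of $X_y$ the sheaf $\F$ is the image of the subbundle $\ker d\pi$. This means that $y\notin Z$.

We have shown that \eqref{bound} is possible only if the smooth fibers are flat and $U$ is disjoint from $f^{-1}(Z)$. In every other case, $\sup_U|\Rm(\omega(t))|_{\omega(t)}\to\infty$. Together with Theorem \ref{easy}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extend}]
Let $\mu:\hat\A\to\A$ be a resolution of the graph of $\Phi$, with induced holomorphic map $\hat\Phi:\hat\A\to X$. Pullbacks of forms by $\Phi$ are defined as $\mu_*\hat\Phi^*$. Then $S=\Phi^*\omega_0$ is a closed positive current on $\A$. Fix $p\in\A_0$.

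\emph{Step 1: it suffices to show that the Lelong number $\nu(S,p)$ is zero.} Write $S=\ddb v$ near $p$. Then $\ddb(v\circ\mu)=\hat\Phi^*\omega_0+[E]$, where $E$ is an effective exceptional $\mathbb{R}$-divisor. If $\nu(S,p)=0$, then by Skoda's theorem $e^{-kv}$ is integrable near $p$ for every $k$. This forces $E$ to be disjoint from $\mu^{-1}(p)$. So $v\circ\mu$ is smooth and plurisubharmonic near this compact connected analytic set, and hence constant on it. Therefore $\hat\Phi^*\omega_0$ vanishes on $\mu^{-1}(p)$, the map $\hat\Phi$ is constant there, and $\Phi$ is holomorphic at $p$.

\emph{Step 2: rescaling.} Choose the coordinates so that $H(0,0)$ is the identity. Work on the universal cover $D\times\C^m$, and define
\[
\sigma_j(z,\zeta)=(e^{-t_j/2}z,\zeta),\qquad T_j=e^{t_j}\sigma_j^*\Phi^*\omega_j .
\]
These are closed positive currents on open sets which exhaust $\C^\kappa\times\C^m$. The form $\chi$ has a smooth potential near $X_y$, so for each $j$ the current $e^{t_j}\Phi^*\omega_j$ differs from $S$ near $\A_0$ by $\ddb$ of a bounded function. Denoting a lift of $p$ by the same letter, we get
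\begin{equation}\label{nu}
\nu(T_j,p)=\nu(S,p)\qquad\text{for all }j .
\end{equation}

In the coordinates $(e^{t_j/2}z,w)$ on $X$, the metric $e^{t_j}\omega_j$ has matrix $H_j$, and for $|\zeta|<\ve$ the map $\Phi\circ\sigma_j$ is $(z,\zeta)\mapsto(z,\Psi(e^{-t_j/2}z,\zeta))$. By continuity from $D^\circ$, the matrix $H(0,w)$ is block diagonal, its first block is constant, and $\Psi(0,\cdot)$ pulls its second block back to $h(0)$. Hence
\begin{equation}\label{tube}
T_j\to\beta\quad\text{locally uniformly on the tube }\ \mathcal{T}=\C^\kappa\times\{|\zeta|<\ve\}.
\end{equation}

Outside an analytic set $T_j$ is smooth. There \eqref{ma} and Lemma \ref{tori} (iii) give
\[
T_j^n=e^{(\vp+\dot\vp)(t_j)\circ\Phi\circ\sigma_j}\,G(e^{-t_j/2}z)\,\beta^n .
\]
By Lemma \ref{local} (ii), this density converges to a constant, uniformly for bounded $z$ and all $\zeta$. The constant is $1$ by \eqref{tube}. The arithmetic-geometric mean inequality now gives, as measures on any compact subset of $\C^\kappa\times\C^m$,
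\begin{equation}\label{trace}
T_j\wedge\beta^{n-1}\geq(1-o(1))\,\beta^n .
\end{equation}

\emph{Step 3: passing to the limit.} Let $\gamma$ be a smooth closed real $(1,1)$-form on $\A$ in the Bott-Chern class of $S$. After shrinking $D$ we can write $T_j=\sigma_j^*\gamma+\ddb u_j$, where $u_j$ is the pullback by $\sigma_j$ of a $\gamma$-PSH function on $\A$. The forms $\sigma_j^*\gamma$ converge smoothly on compact sets to the pullback of $\gamma|_{\A_0}$. For $z\in D^\circ$ the form $\gamma|_{\A_z}$ is cohomologous to $h(z)$, so by continuity
\[
\gamma|_{\A_0}=\beta|_{\A_0}+\ddb\xi
\]
for a smooth function $\xi$ on $\A_0$.

By \eqref{tube}, we may subtract from $u_j$ pluriharmonic functions of $z$, defined on balls which exhaust $\C^\kappa$, so that $u_j(z,0)\to|z|^2$ locally uniformly. For bounded $z$ and large $j$, the function $u_j(z,\cdot)$ is $C\beta$-PSH on a torus close to $\A_0$. So its average over $\{|\zeta|<\ve/2\}$ is at least $\sup_\zeta u_j(z,\zeta)-C$. By \eqref{tube} its Laplacian on that ball is at most $C$, so the same average is at most $u_j(z,0)+C$. Thus
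\[
\sup_\zeta u_j(z,\zeta)\leq u_j(z,0)+C,
\]
where $C$ does not depend on $z$. It follows that a subsequence of $u_j$ converges in $L^1_{\rm loc}$ to a $\Lambda_0$-periodic quasi-plurisubharmonic function $u\leq|z|^2+C$. Hence $T_j$ converges weakly to
\[
T=\beta+\ddb\psi,\qquad \psi=u+\xi-|z|^2 .
\]
The function $\psi$ is defined on $\C^\kappa\times\A_0$ and is bounded above. It is subharmonic by \eqref{trace}, and it is pluriharmonic on $\mathcal{T}$ by \eqref{tube}.

\emph{Step 4: $\psi$ is constant.} By Liouville's theorem, $\psi$ does not depend on $z$ on $\mathcal{T}$. Let $\psi^*$ be the upper semicontinuous regularization of $\sup_{a\in\C^\kappa}\psi(z+a,\zeta)$. It is subharmonic and independent of $z$, so it is a subharmonic function on the compact torus $\A_0$, and therefore a constant. We have $\psi\leq\psi^*$, with equality on $\mathcal{T}$. So $\psi$ attains its maximum, and it is constant by the strong maximum principle.

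Thus $T=\beta$. Lelong numbers are upper semicontinuous under weak convergence, so \eqref{nu} gives $\nu(S,p)\leq\nu(\beta,p)=0$. By Step 1, the proof is complete.
\end{proof}

The blowup in Theorem \ref{main} is always seen by the holomorphic sectional curvature. Indeed $R$ is bounded, and it is a fixed multiple of the average of the holomorphic sectional curvature over the unit sphere. So an upper bound for the latter bounds the whole curvature tensor. Hence the supremum of the holomorphic sectional curvature tends to $+\infty$ on every open set which meets $\Sigma$.

\section{Collapsing Ricci-flat K\"ahler metrics}\label{sectcy}

Let $X$, $f$ and $\chi$ now be as in Theorem \ref{cy}, and let $\Omega$ be a Ricci-flat volume form. With $\hat\omega_t=\chi+e^{-t}\omega_0$, the Ricci-flat metrics $\omega(t)=\hat\omega_t+\ddb\vp(t)$ solve
\begin{equation}\label{macy}
\omega(t)^n=c_te^{-mt}\Omega,\qquad \int_X\vp(t)\,\Omega=0,
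\end{equation}
where the constants $c_t$ converge to some $c_\infty>0$. Theorem \ref{known} remains true with the statement about $\dot\vp$ omitted, and with $c_\infty$ in place of $e^{\vp_\infty}$ in \eqref{limit}. See \cite{EGZ, DPa, To, TWY, TZ}, and \cite{CT} when $m=0$.

\begin{proof}[Proof of Theorem \ref{cy}]
The proof of the first claim of Lemma \ref{unif} is unchanged, with $v=\vp_\infty$. In Section \ref{sectproof}, the flow entered only through Theorem \ref{known} and through the uniform convergence, near $X_y$, of the density in \eqref{ma} to the density in \eqref{limit}. For \eqref{macy} this convergence is trivial. So a curvature bound on $U$ along a sequence $t_j\to\infty$ again implies that the smooth fibers are flat and that $f(U)\cap Z=\emptyset$.

Conversely, suppose that the smooth fibers are flat and that $y\notin Z$. The form $\chi$ dominates a multiple of $f^*\omega_{FS}$, so in the proof of Lemma \ref{model} we still have $\hat\omega_t+c_0\ddb\theta\geq c_0\omega'$. The three differential inequalities there hold with $-\Delta$ in place of $\de_t-\Delta$, and the maximum principle at each fixed $t$ gives \eqref{schwarz}. As in Theorem \ref{easy}, it follows that $\rho+\vp_\infty$ is smooth and strictly plurisubharmonic on $D$, and that $\vp(t)\to\vp_\infty$ uniformly near $X_y$. The functions
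\[
u_t(z,\zeta)=(c_\infty/c_t)^{1/n}\bigl(\rho+e^{-t}(\eta+\xi)+\vp(t)\bigr)(z,e^{t/2}\zeta)
\]
all solve $(\ddb u_t)^n=c_\infty G(z)\beta^n$, and they converge uniformly to the smooth strictly plurisubharmonic function $\rho+\vp_\infty+\eta$. By Savin's theorem \cite{Sa} and the Schauder estimates, they converge smoothly near the origin. The curvature bound and the smooth convergence of $\omega(t)$ near $X_y$ follow as before.
\end{proof}

\end{document}
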